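\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Sing}{\operatorname{Sing}}

\title[Dicriticalness and Canonical Foliations]{Dicriticalness and Invariant Hypersurfaces for Canonical Codimension One Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In ambient dimension three, canonical singularities of codimension one foliations are known to be non-dicritical. We prove that this holds on complex manifolds of any dimension. As a consequence, every canonical germ of codimension one foliation on $(\C^n,0)$ has an invariant hypersurface.
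\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Our subject is the relation between two classes of singularities of codimension one holomorphic foliations. The non-dicritical singularities are known to carry invariant hypersurfaces. The canonical singularities come from birational geometry. Cascini and Spicer \cite{Cas-S} proved that, in dimension three, the second class is contained in the first one. For smooth ambient spaces, we remove the restriction on the dimension:

\begin{theorem}\label{teo:main}
Let $\F$ be a codimension one singular holomorphic foliation on a complex manifold $X$ of any dimension. If $\F$ is dicritical at some point, there is a non-invariant prime divisor $E$ over $X$, with center in $\Sing\F$, whose discrepancy satisfies $a(E,\F)\leq -1$. In particular, a canonical foliation is non-dicritical at every point. If $X$ and $\F$ are algebraic, then $E$ can be taken algebraic.
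\end{theorem}

The interest of non-dicriticalness goes back to Thom's question on invariant hypersurfaces. They always exist on $(\C^2,0)$, by the theorem of Camacho and Sad \cite{Cam-S}, but Jouanolou \cite{Jou} found dicritical germs on $(\C^3,0)$ that have none. Non-dicritical germs have one, by the work of Cano and Cerveau \cite{Can-C} in dimension three and of Cano and Mattei \cite{Can-M} in general. In the absence of saddle-nodes, Cano, Mattei and Ravara-Vago \cite{Can-M-RV} locate one in each of the pieces cut out by the nodal blocks.

Canonical singularities of foliations were introduced by McQuillan \cite{McQ}. The theorem of \cite{Cas-S} holds on threefolds with klt singularities. Its proof uses Cano's reduction of singularities \cite{Can} and the foliated minimal model program. With the same tools, Spicer and Svaldi \cite{Spi-S} found invariant surfaces for log canonical germs on $(\C^3,0)$. The recent survey \cite{Cas-S2} presents the existence of invariant surfaces at canonical points as a key ingredient of the three-dimensional program. It rests on two facts: the theorem of Cano and Cerveau, which has a version in any dimension, and the non-dicriticalness of canonical points. As far as we know, the second fact was open for $n\geq4$, even on $(\C^n,0)$, outside special classes such as toric or algebraically integrable foliations (see \cite{Cha-C,CHLX}). Theorem \ref{teo:main} gives the following consequence.

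\begin{theorem}\label{teo:hypersurface}
Every germ of canonical codimension one foliation on $(\C^n,0)$ has a germ of invariant analytic hypersurface through the origin.
\end{theorem}

Let us describe the two notions for a foliation $\omega=0$ on an open set of $\C^n$, where $\omega=\sum a_idx_i$. The foliation is dicritical at a point when some family of discs contained in leaves passes through the singular locus there, while moving from one leaf to another. It is canonical when the form
$$
\Omega=\frac{dx_1\wedge\cdots\wedge dx_{n-1}}{a_n},
$$
restricted to the leaves, acquires no poles after blow-ups. A dicritical family gives rise to a non-invariant divisor, but $\Omega$ may vanish along it to a high order, see Example \ref{ex:pencil}. The problem is to find a different divisor, along which $\Omega$ has a pole.

The argument also applies in higher codimension and on some singular spaces:

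\begin{theorem}\label{teo:singular}
Let $\F$ be a canonical foliation of codimension $q$ on a normal complex space $X$. Assume that one of the following conditions holds:
\begin{enumerate}
\item[a)] $X$ is a manifold and the conormal sheaf of $\F$ is locally free.
\item[b)] $q=1$, the space $X$ is a local complete intersection whose singular locus has codimension at least three, and $K_\F$ is Cartier.
\item[c)] $q=1$ and $X$ has quotient singularities.
\end{enumerate}
Then every prime divisor over $X$ whose center has dimension less than $q$ is invariant.
\end{theorem}

We do not treat general klt ambient spaces. Nor do we obtain invariant hypersurfaces for log canonical germs that are not canonical.

The proofs bear some resemblance to the method of \cite{Can-M,Can-M-RV}, where a question in dimension $n$ is tested on a two-dimensional section, and the section is moved until it reaches a position of equireduction. In \cite{Can-M-RV} a reduction of singularities is given in advance, and the section moves with a line in the first exceptional divisor. Here we use no reduction of singularities of the foliation. We view a dicritical section as a family of discs contained in leaves, and we move it in the space of all such discs. If $a_n$ has $k$ zeros on a disc, this space is locally cut out by $k$ equations. The holonomy along the boundary of the disc is trivial, and this makes one of the equations redundant. Near a general point of the space, all the discs are lifted by the same sequence of blow-ups. The redundant equation then appears as a pole of $\Omega$ along the last divisor.

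Deforming a curve by counting equations is an idea of Mori \cite{Mor}. The relation between such counts and discrepancies on complete intersections appears in the work on jet schemes \cite{Mus,Ein-M-Y}. The removal of an obstruction by an integral identity is in the spirit of Bloch's semiregularity \cite{Blo}.

\section{Preliminaries}

Throughout, $X$ is an irreducible normal complex space of dimension $n$, and $\F$ is a singular holomorphic foliation on $X$ of codimension $q$, with $1\leq q<n$. Its rank is $d=n-q$. We write $\Sing(X,\F)$ for the set of points where $X$ or $\F$ is singular, and $\Sing\F$ when $X$ is a manifold. This set is analytic of codimension at least two. On its complement, the tangent spaces to the leaves form a vector bundle $T_\F$.

``Zariski closed'' means closed analytic. When $X$ and $\F$ are algebraic, it may be read as closed algebraic everywhere, and then all the modifications that we construct are algebraic.

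\subsection{Discrepancies}
The canonical sheaf $\cO(K_\F)$ is the reflexive extension to $X$ of $\det T_\F^*$. We assume that $\cO(mK_\F)$ is invertible for some $m\geq1$.

A {\em prime divisor over $X$} is a prime divisor $E$ in a normal space $Y$, endowed with a proper bimeromorphic morphism $\pi:Y\to X$. Its {\em center} is $\pi(E)$. At a general point of $E$, both $Y$ and $E$ are smooth and the transform $\F_Y$ of $\F$ is regular. Let $h$ be a reduced equation of $E$ at such a point, and let $\Omega$ be a local generator of $\cO(mK_\F)$. The {\em discrepancy} $a=a(E,\F)$ is defined by
\begin{equation}\label{eq:discrepancy}
\pi^*\Omega=h^{ma}\,\Omega_Y,
\end{equation}
where $\Omega_Y$ is a local generator of $\cO(mK_{\F_Y})$. It is an integer when $K_\F$ is Cartier. The divisor $E$ is {\em invariant} if it is a union of leaves of $\F_Y$ near its general points.

\begin{definition}
The foliation $\F$ is {\em canonical} if $a(E,\F)\geq0$ for every prime divisor $E$ over $X$. It is {\em log canonical} if $a(E,\F)\geq0$ for the invariant ones and $a(E,\F)\geq-1$ for the others. A germ is canonical if it has a canonical representative.
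\end{definition}

\begin{remark}\label{rk:center}
Near a point outside $\Sing(X,\F)$, a generator of $\cO(K_\F)$ is the restriction to the leaves of a holomorphic $d$-form. Hence a divisor with negative discrepancy has its center in $\Sing(X,\F)$.
\end{remark}

\subsection{Foliated Spaces of Complete Intersection Type}

\begin{definition}
The pair $(X,\F)$ is of {\em complete intersection type} if each point of $X$ has a neighborhood that embeds in an open set of $\C^{n+r}$ on which there are:
\begin{enumerate}
\item holomorphic functions $f=(f_1,\ldots,f_r)$ generating the ideal of $X$;
\item holomorphic $1$-forms $\omega=(\omega_1,\ldots,\omega_q)$ such that $T_\F=\ker df\cap\ker\omega$ at the points of $X\setminus\Sing(X,\F)$.
\end{enumerate}
\end{definition}

A codimension one foliation on a manifold is of this type, with $r=0$ and $q=1$. The reader interested only in Theorems \ref{teo:main} and \ref{teo:hypersurface} may keep these values in mind.

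We regard $f$ and $\omega$ as column vectors. Let $A$ be the $(r+q)\times(n+r)$ matrix whose rows are the coefficients of the $df_i$ and of the $\omega_j$. Split the coordinates as $(x,y)\in\C^d\times\C^{r+q}$. Denote by $A_y$ the square submatrix of $A$ corresponding to $y$, and put $J=\det A_y$. At a point of $X$ where $J\neq0$, both $X$ and $\F$ are nonsingular.

\begin{lemma}\label{lema:generator}
The sheaf $\cO(K_\F)$ is invertible. If $J$ does not vanish identically on $X$, a local generator is
$$
\Omega=\frac{dx_1\wedge\cdots\wedge dx_d}{J}.
$$
\end{lemma}
\begin{proof}
Outside $\Sing(X,\F)$, the matrix $A$ has rank $r+q$ and its kernel is $T_\F$. Up to sign, the maximal minors of $A$ are the Pl\"ucker coordinates of this kernel. They define a nowhere vanishing section of $\det T_\F$, on which $dx_1\wedge\cdots\wedge dx_d$ takes the value $\pm J$. The dual section is $\pm\Omega$. It generates $\cO(K_\F)$, because $X$ is normal and $\Sing(X,\F)$ has codimension at least two.
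\end{proof}

\section{Dicritical Sections}

We use the definition of dicriticalness in \cite[Definition 1]{Can-M-RV}. A codimension one foliation $\omega=0$ on a manifold $X$ is {\em dicritical at $x_0$} if there is a germ $\varphi:(\C^2,0)\to(X,x_0)$ such that, in suitable coordinates $(t,s)$,
\begin{equation}\label{eq:dicritical}
\varphi^*\omega=g(t,s)\,ds,\qquad g\not\equiv0,\qquad g(0,s)\equiv0.
\end{equation}
The following variant is adapted to any codimension.

\begin{definition}
Let $(X,\F)$ be of complete intersection type. A {\em dicritical section at $x_0\in X$} is a germ $\varphi:(\C\times\C^q,0)\to(X,x_0)$, with coordinates $(t,s)$ in the source, such that:
\begin{enumerate}
\item The curve $\gamma(t)=\varphi(t,0)$ is not contained in $\Sing X$.
\item We have $\varphi^*\omega=g(t,s)\,ds$, for a holomorphic $q\times q$ matrix $g$.
\item The function $\det g(t,0)$ has an isolated zero at $t=0$.
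\end{enumerate}
\end{definition}

\begin{remark}\label{rk:shift}
Suppose that $\varphi$ satisfies \eqref{eq:dicritical}. For a general small $s_0$ we have $g(t,s_0)\not\equiv0$. Then $\varphi(t,s_0+s)$ is a dicritical section at the point $\varphi(0,s_0)$.
\end{remark}

\begin{lemma}\label{lema:section}
Let $(X,\F)$ be of complete intersection type, and let $E$ be a non-invariant prime divisor over $X$. Assume that the center of $E$ has dimension less than $q$, or that $X$ is a manifold and the center is contained in $\Sing\F$. Then there is a dicritical section at a point of the center, with $\det g(0,s)\equiv0$.
\end{lemma}
\begin{proof}
At a general point of $E$, the foliation $\F_Y$ is regular and transverse to $E$. Take coordinates $(t,s,v)$ at this point, with $s\in\C^q$, in which $E=(t=0)$ and $\F_Y$ is given by $ds=0$. Then $\pi^*\omega=G\,ds$ for a holomorphic matrix $G$ with $\det G\not\equiv0$.

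Under either hypothesis, the pull-back of $\omega_1\wedge\cdots\wedge\omega_q$ to $E$ is zero. This means that $\det G$ vanishes on $E$. Since the point is general, $\det G$ is a positive power of $t$ times a unit, and $\pi^{-1}(\Sing X)$ is locally contained in $E$. We take $\varphi(t,s)=\pi(t,s,0)$.
\end{proof}

\section{Equireduction of Polar Families}

In this section $(X,\F)$ need not be of complete intersection type. We show that a pole found on a family of leaves can be transferred to a divisor over $X$.

\begin{definition}\label{def:polar}
A {\em polar family} consists of a connected complex manifold $W$, a submersion $s:W\to\C^q$, a connected smooth hypersurface $H\subset W$ on which $s$ is still a submersion, and a holomorphic map $\Phi:W\to X$, with the following properties:
\begin{enumerate}
\item The map $\Phi$ has generic rank $n$.
\item We have $d\Phi(\ker ds)\subset T_\F$ outside $\Phi^{-1}(\Sing(X,\F))$.
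\item There are holomorphic vector fields $\xi_1,\ldots,\xi_d$ in $\ker ds$, and a generator $\Omega$ of $\cO(mK_\F)$ near $\Phi(W)$, such that the function
$$
R=\Omega\big((d\Phi(\xi_1)\wedge\cdots\wedge d\Phi(\xi_d))^{\otimes m}\big)
$$
is meromorphic on $W$ and has a pole along $H$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pro:polar}
Given a polar family, there is a non-invariant prime divisor $E$ over $X$ with $a(E,\F)<0$, whose center is the Zariski closure of $\Phi(H)$.
\end{proposition}
\begin{proof}
The function $R$ is holomorphic outside $\Phi^{-1}(\Sing(X,\F))$. Hence $\Phi(H)$ is contained in $\Sing(X,\F)$. We repeatedly replace $W$ by a small neighborhood of a general point of $H$. By the identity theorem, this does not change the Zariski closure of the image of $H$ under a holomorphic map.

We first blow up the successive images of $H$, as in Zariski's treatment of divisorial valuations \cite[Lemma 2.45]{Kol-M}. Let $X_0\to X$ be a resolution of singularities of the space $X$. By (1), the map $\Phi$ lifts to a meromorphic map to $X_0$, which is holomorphic at a general point of $H$.

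Suppose that we have a proper modification $X_j\to X$ and a lifting $\Phi_j:W\to X_j$ with values in the smooth locus. Let $Z_j$ be the Zariski closure of $\Phi_j(H)$. It is irreducible and different from $X_j$. Let $\nu_j$ be the order along $H$ of the ideal generated by the $n\times n$ minors of $d\Phi_j$. By (1), it is a non-negative integer.

Assume that $Z_j$ has codimension $c\geq2$, and let $X_{j+1}$ be the blow-up of $X_j$ with center $Z_j$. After shrinking $W$, the map $\Phi_j$ avoids $\Sing Z_j$, and it pulls back the ideal of $Z_j$ to the ideal of $eH$, for some $e\geq1$. Hence it lifts to a map $\Phi_{j+1}$ with values in the smooth locus of $X_{j+1}$. The Jacobian determinant of the blow-up vanishes to order $c-1$ along the exceptional divisor. Therefore
$$
\nu_{j+1}=\nu_j-e(c-1)<\nu_j.
$$
After finitely many steps we reach an index $\ell$ for which $E=Z_\ell$ is a divisor. The space $X_\ell$ is smooth at the general points of $E$, so $E$ defines a prime divisor over $X$. Its center is the Zariski closure of $\Phi(H)$.

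Since $\Phi_\ell(H)$ is Zariski dense in $E$, we may assume that $\Phi_\ell$ takes its values near a general point of $E$, where \eqref{eq:discrepancy} holds. By (2) and continuity, the vectors $d\Phi_\ell(\xi_i)$ are tangent to the transform of $\F$. Thus $R$ is the product of $(h\circ\Phi_\ell)^{ma}$ and a holomorphic function. As $R$ has a pole along $H$, we conclude that $a<0$.

If $E$ were invariant, we could choose $h$ to be a local first integral. Then $h\circ\Phi_\ell$ would locally be a function of $s$ that vanishes on $H$. Since $s|_H$ is a submersion, it would vanish identically. This contradicts (1).
\end{proof}

\section{Discrepancies of Dicritical Foliations}

This section contains the proof of Theorem \ref{teo:main}. We obtain it from a more precise statement.

\begin{theorem}\label{teo:technical}
Let $(X,\F)$ be of complete intersection type, and suppose that there is a dicritical section at $x_0$. Then there is a non-invariant prime divisor $E$ over $X$, whose center contains $x_0$, such that $a(E,\F)\leq-1$.
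\end{theorem}

Let us deduce Theorem \ref{teo:main}. If $\F$ is dicritical at some point, Remark \ref{rk:shift} gives a dicritical section. Theorem \ref{teo:technical} provides the divisor, and its center lies in $\Sing\F$ by Remark \ref{rk:center}.

\subsection{Structure of the proof}
By Lemma \ref{lema:generator}, the discrepancies are integers. In view of Proposition \ref{pro:polar}, it is enough to prove the following.

\begin{proposition}\label{pro:family}
Under the hypotheses of Theorem \ref{teo:technical}, there is a polar family such that $x_0$ belongs to the Zariski closure of $\Phi(H)$.
\end{proposition}

We first build a first integral along the boundary of the disc $\gamma$. Next, we use it to show that the deformations of $\gamma$ tangent to $\F$ are defined by $k-1$ equations, where $k$ is the order of $J\circ\gamma$. Finally, we compare these $k-1$ equations with the $k$ zeros of $J$ on a deformed disc.

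Let $\D$ be the open unit disc. A dot denotes the derivative with respect to $t$. Consider the Banach algebras
$$
B_0=\Big\{\sum c_it^i;\ \sum|c_i|<\infty\Big\},\qquad
B_1=\Big\{\sum c_it^i;\ \sum(1+i)|c_i|<\infty\Big\}.
$$
The elements of $B_1$ are of class $C^1$ on $\overline\D$. The inclusion $B_1\subset B_0$ is compact. The derivative $B_1\to B_0$ is onto and has a one-dimensional kernel.

Let $\varphi$ be the dicritical section, and take $x_0$ as the origin of $\C^{n+r}$. For small $t\neq0$, the point $\gamma(t)$ is a smooth point of $X$ and $\det g(t,0)\neq0$. Hence $A$ has rank $r+q$ at $\gamma(t)$. We can therefore split the coordinates in such a way that $J\circ\gamma\not\equiv0$. Put
$$
k=\operatorname{ord}_0(J\circ\gamma).
$$
After replacing $t$ by $\varepsilon t$, with $\varepsilon$ small, we have the following properties:
\begin{enumerate}
\item[(N1)] The map $\varphi$ is holomorphic near $\overline\D\times\{0\}$. The $B_1$-norms of the components of $\gamma$ are smaller than the radius of a polydisc on which $f$ and $\omega$ converge.
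\item[(N2)] The functions $\det g(t,0)$ and $J(\gamma(t))$ do not vanish for $0<|t|\leq1$.
\item[(N3)] We have $A_y(\gamma(t))=P(t)\operatorname{diag}(t^{e_1},\ldots,t^{e_{r+q}})\,Q(t)$, where $P$ and $Q$ are holomorphic and invertible near $\overline\D$, and $\sum e_i=k$.
\end{enumerate}
Property (N3) is the Smith normal form over $\C\{t\}$. We write $g_0(t)=g(t,0)$. Since $\det g_0(0)=0$, the matrix $g_0^{-1}$ has a pole at the origin. We fix a polynomial vector $\psi\in\C[t]^q$ such that
\begin{equation}\label{eq:psi}
\oint_{|t|=1}g_0(t)^{-1}\psi(t)\,dt\neq0.
\end{equation}
This is the only place where we use that $\det g_0$ vanishes at the origin.

\subsection{A first integral along the boundary}

\begin{lemma}\label{lema:integral}
There are $\rho>0$ and continuous maps $u(t,z)\in\C^q$ and $\lambda(t,z)\in\operatorname{GL}_q(\C)$, defined for $|t|=1$ and $z\in X$ with $|z-\gamma(t)|<\rho$, such that:
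\begin{enumerate}
\item They are holomorphic in $z$ and locally independent of $t$.
\item We have $d_zu=\lambda\,\omega$ on $X$.
\item We have $u(t,\varphi(t,s))=s$ for small $s$, and $\lambda(t,\gamma(t))=g_0(t)^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $t_1$ with $|t_1|=1$. By (N2), the pair $(X,\F)$ is nonsingular at $\gamma(t_1)$, and $s\mapsto\varphi(t_1,s)$ is a transversal to $\F$. Hence there is a unique germ of first integral $u_{t_1}:(X,\gamma(t_1))\to(\C^q,0)$ such that $u_{t_1}(\varphi(t_1,s))=s$. It is a submersion.

The curves $t\mapsto\varphi(t,s)$ are tangent to $\F$. Thus $u_{t_1}(\varphi(t,s))=s$ for $t$ near $t_1$. By uniqueness, the germ of $u_{t_1}$ at $\gamma(t)$ is $u_t$. By compactness of the circle, these germs define $u$ for some $\rho>0$. Property (2) defines $\lambda$. Differentiating $u(t,\varphi(t,s))=s$ with respect to $s$, we get $\lambda(t,\gamma(t))g_0(t)=\operatorname{Id}$.
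\end{proof}

Let $\delta\in B_1^{n+r}$ be a disc close to $\gamma$, with values in $X$. On the unit circle we have
\begin{equation}\label{eq:derivative}
\frac{d}{dt}\,u(t,\delta(t))=\lambda(t,\delta(t))\,\omega_\delta(\dot\delta).
\end{equation}
The function $u(t,\delta(t))$ is single valued. So, whether or not $\delta$ is tangent to $\F$, we have
\begin{equation}\label{eq:period}
\oint_{|t|=1}\lambda(t,\delta(t))\,\omega_\delta(\dot\delta)\,dt=0.
\end{equation}

\subsection{The linearized equations}
Extend $u(1,\cdot)$ to a holomorphic map $U$ on a neighborhood of $\gamma(1)$ in $\C^{n+r}$. Let $\cP$ be the space of polynomial maps $\C\to\C^d$ of degree less than $k$. For small $p\in\cP$, $s\in\C^q$ and $\eta\in B_1^{r+q}$, consider the disc
\begin{equation}\label{eq:disc}
\delta=\varphi(\cdot,s)+(p,\eta).
\end{equation}
Here $p$ is added to the coordinates $x$, and $\eta$ to the coordinates $y$. Put
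$$
{\mathcal G}(p,s,\eta)=\big(f\circ\delta,\ \omega_\delta(\dot\delta),\ U(\delta(1))-s\big)\in{\mathbb E},
\qquad
{\mathbb E}=B_1^r\times B_0^q\times\C^q.
$$
By (N1), the map $\mathcal G$ is holomorphic near the origin. Moreover ${\mathcal G}(0,s,0)=0$.

We identify $\eta$ with the vector field $(0,\eta)$ along $\gamma$. The derivative of $\mathcal G$ with respect to $\eta$ at the origin is
$$
\eta\mapsto\big(df_\gamma(\eta),\ L(\eta),\ dU(\eta(1))\big),
\qquad
L(\eta)=\frac{d}{dt}\big(\omega_\gamma(\eta)\big)+d\omega_\gamma(\eta,\dot\gamma).
$$

\begin{lemma}\label{lema:linear}
The operator ${\mathcal L}:B_1^{r+q}\times\C\to{\mathbb E}$ given by
$$
{\mathcal L}(\eta,b)=\big(df_\gamma(\eta),\ L(\eta)-b\psi,\ dU(\eta(1))\big)
$$
is injective, and its image is closed of codimension $k-1$. In particular $k\geq1$.
\end{lemma}
\begin{proof}
Let us compute the index. The map $\eta\mapsto(df_\gamma(\eta),\omega_\gamma(\eta))$ is the multiplication by $A_y\circ\gamma$ on $B_1^{r+q}$. By (N3), it is a Fredholm operator of index $-k$. Differentiating its last $q$ components adds $q$ to the index. The term $d\omega_\gamma(\eta,\dot\gamma)$ is a compact operator from $B_1^{r+q}$ to $B_0^q$, so it does not change the index. The factor $\C^q$ of $\mathbb E$ subtracts $q$, and the variable $b$ adds one. Hence $\mathcal L$ is Fredholm of index $1-k$.

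It remains to prove injectivity. Suppose that ${\mathcal L}(\eta,b)=0$, and put $\beta=\omega_\gamma(\eta)$. Since $df_\gamma(\eta)=0$, the vector $\eta(t)$ is tangent to $X$ for $0<|t|\leq1$.

Near such a point $\gamma(t)$, the integrability of $\F$ gives $d\omega=\theta\wedge\omega$ on $X$, for a matrix $\theta$ of holomorphic $1$-forms. Recall that $\omega_\gamma(\dot\gamma)=0$. For any vector field $\zeta$ along $\gamma$ that is tangent to $X$, we get
$$
L(\zeta)=\frac{d}{dt}\big(\omega_\gamma(\zeta)\big)-\theta(\dot\gamma)\,\omega_\gamma(\zeta).
$$
The fields $\zeta=\partial\varphi/\partial s_i(\cdot,0)$ satisfy $L(\zeta)=0$, because all the discs $\varphi(\cdot,s)$ are tangent to $\F$. The corresponding vectors $\omega_\gamma(\zeta)$ are the columns of $g_0$. Hence $\dot g_0=\theta(\dot\gamma)g_0$, and therefore
$$
b\,g_0^{-1}\psi=g_0^{-1}L(\eta)=\frac{d}{dt}\big(g_0^{-1}\beta\big),\qquad 0<|t|\leq1.
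$$
Integrating over the unit circle and using \eqref{eq:psi}, we find $b=0$. Thus $g_0^{-1}\beta$ is constant. By Lemma \ref{lema:integral}, its value at $t=1$ is $dU(\eta(1))=0$. So $\beta=0$ and $(A_y\circ\gamma)\eta=0$. This gives $\eta=0$.
\end{proof}

\subsection{Moving the section}
Choose a complement $C\subset{\mathbb E}$ of the image of $\mathcal L$. It has dimension $k-1$. Consider the equation
\begin{equation}\label{eq:implicit}
{\mathcal G}(p,s,\eta)=(0,b\psi,0)+c,
\end{equation}
with unknowns $(\eta,b,c)\in B_1^{r+q}\times\C\times C$. By Lemma \ref{lema:linear}, its linearization with respect to the unknowns is an isomorphism. The implicit function theorem gives a unique small solution. It depends holomorphically on $\sigma=(p,s)$, in a ball centered at the origin of $\cP\times\C^q$. By uniqueness, the solution is zero when $p=0$.

The set $c(\sigma)=0$ is defined in this ball by $k-1$ equations. Let $S$ be an irreducible component of it that contains the subspace $p=0$. Then
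\begin{equation}\label{eq:dimension}
\dim S\geq\dim\cP+q-(k-1).
\end{equation}
For $\sigma\in S$, let $\delta_\sigma$ be the disc given by \eqref{eq:disc}. Note that $\delta_0=\gamma$.

\begin{lemma}\label{lema:redundant}
If the ball is small enough, the following holds for every $\sigma=(p,s)\in S$:
\begin{enumerate}
\item The disc $\delta_\sigma$ takes its values in $X$, and $\omega_{\delta_\sigma}(\dot\delta_\sigma)=0$.
\item We have $u(t,\delta_\sigma(t))=s$ for $|t|=1$.
\item The function $J\circ\delta_\sigma$ has no zeros on the unit circle. It has exactly $k$ zeros in $\D$, counted with multiplicity.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $c(\sigma)=0$, equation \eqref{eq:implicit} says that
$$
f\circ\delta_\sigma=0,\qquad \omega_{\delta_\sigma}(\dot\delta_\sigma)=b\psi,\qquad U(\delta_\sigma(1))=s.
$$
In particular $\delta_\sigma$ takes its values in $X$, and \eqref{eq:period} gives
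$$
b\oint_{|t|=1}\lambda(t,\delta_\sigma(t))\,\psi(t)\,dt=0.
$$
For $\sigma=0$, this integral is the nonzero vector \eqref{eq:psi}. It is still nonzero for small $\sigma$. Hence $b=0$, which proves (1). By \eqref{eq:derivative}, the function $u(t,\delta_\sigma(t))$ is constant on the circle. Its value at $t=1$ is $s$, which proves (2). Property (3) follows from (N2) and Rouch\'e's theorem.
\end{proof}

\subsection{End of the proof}
We need an elementary fact about polynomials.

\begin{lemma}\label{lema:polynomials}
Let $V\subset\cP$ be a vector subspace of codimension at most $k-1$. Take distinct points $t_1,\ldots,t_l\in\C$ and positive integers $k_1,\ldots,k_l$ with sum $k$. There are an index $j$ and elements $p_1,\ldots,p_d\in V$ such that
$$
\operatorname{ord}_{t_j}\det(p_1,\ldots,p_d)<k_j.
$$
\end{lemma}
\begin{proof}
Let $M$ be the quotient of $\C[t]^d$ by the $\C[t]$-submodule generated by $V$. Let $M_i\subset M$ be the image of the vectors of degree less than $i$. We have
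$$
0=M_0\subset M_1\subset\cdots\subset M_k,\qquad \dim_\C M_k\leq k-1.
$$
Hence $M_i=M_{i+1}$ for some $i<k$. This subspace contains $M_1$ and is stable under multiplication by $t$, so it equals $M$. Thus $\dim_\C M\leq k-1$.

By the theory of elementary divisors, the greatest common divisor of the determinants $\det(p_1,\ldots,p_d)$, with all $p_i\in V$, is a nonzero polynomial of degree $\dim_\C M$. It is not divisible by $\prod(t-t_j)^{k_j}$, which has degree $k$.
\end{proof}

Define $\Phi:\D\times S\to X$ by $\Phi(t,\sigma)=\delta_\sigma(t)$. The set $S$ is irreducible and contains the subspace $p=0$, so the projection $s:S\to\C^q$ has generic rank $q$. Choose a nonempty connected open set $T$ of smooth points of $S$ with the following two properties:
\begin{enumerate}
\item[-] The map $s$ is a submersion on $T$.
\item[-] The distinct zeros of $J\circ\delta_\sigma$ in $\D$ are holomorphic functions $t_1(\sigma),\ldots,t_l(\sigma)$ on $T$, with constant multiplicities $k_1,\ldots,k_l$.
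\end{enumerate}
The second property holds locally wherever the number of distinct zeros is maximal. By Lemma \ref{lema:redundant}, we have $\sum k_j=k$.

Fix $\sigma_0\in T$, and let $V$ be the kernel of $ds$ on the tangent space to $T$ at $\sigma_0$. It is a subspace of $\cP$. By \eqref{eq:dimension}, its codimension is at most $k-1$. Apply Lemma \ref{lema:polynomials} to $V$ and the points $t_i(\sigma_0)$. We obtain an index $j$ and vectors $p_1,\ldots,p_d\in V$. After shrinking $T$ around $\sigma_0$, extend these vectors to holomorphic vector fields $\xi_1,\ldots,\xi_d$ on $T$ that lie in $\ker ds$. Put
$$
W=\D\times T,\qquad H=\{(t_j(\sigma),\sigma);\ \sigma\in T\}.
$$
We regard $s$ and the $\xi_i$ as defined on $W$. The map $s$ is a submersion on $W$ and on $H$. Let us check the three conditions of Definition \ref{def:polar}.

{\em Condition (2).} The vector $d\Phi(\partial/\partial t)$ is annihilated by $\omega$, by Lemma \ref{lema:redundant}. Let $v$ be a tangent vector to $T$ at $\sigma$. The derivative of $\delta_\sigma$ in the direction $v$ is an element $\zeta_v\in B_1^{n+r}$, and $\zeta_v(t)=d\Phi_{(t,\sigma)}(v)$ for $t\in\D$. Differentiating the identity $u(t,\delta_\sigma(t))=s$, we get
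\begin{equation}\label{eq:variation}
\lambda(t,\delta_\sigma(t))\,\omega(\zeta_v(t))=ds(v),\qquad |t|=1.
\end{equation}
If $ds(v)=0$, then $\omega(\zeta_v)$ vanishes on the circle, and hence on the whole disc.

{\em Condition (3).} Each $\xi_i(\sigma)$ is an element of $\cP$. By \eqref{eq:disc}, the $x$-component of $d\Phi_{(t,\sigma)}(\xi_i)$ is the value $\xi_i(\sigma)(t)$. For the generator $\Omega$ of Lemma \ref{lema:generator}, we obtain
$$
R=\frac{\Delta}{J\circ\Phi},\qquad
\Delta(t,\sigma)=\det\big(\xi_1(\sigma)(t),\ldots,\xi_d(\sigma)(t)\big).
$$
The order of $J\circ\Phi$ along $H$ is $k_j$. The order of $\Delta$ along $H$ is at most the order of $\Delta(\cdot,\sigma_0)$ at $t_j(\sigma_0)$, which is less than $k_j$. Hence $R$ has a pole along $H$.

{\em Condition (1).} Take tangent vectors $v_1,\ldots,v_q$ to $T$ at $\sigma_0$ whose images under $ds$ form a basis of $\C^q$. By \eqref{eq:variation}, the matrix with columns $\omega(\zeta_{v_i})$ is invertible on the circle. Hence it is invertible at a general point $t\in\D$. At such a point we also have $\Delta(t,\sigma_0)\neq0$. So the $d$ vectors $d\Phi(\xi_i)$ are independent and lie in $\ker\omega$, while the $q$ vectors $d\Phi(v_i)$ are independent modulo $\ker\omega$. Thus $\Phi$ has rank $d+q=n$ at $(t,\sigma_0)$.

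We have obtained a polar family. Let $Z$ be the Zariski closure of $\Phi(H)$. It remains to see that $x_0\in Z$. Let $\Sigma\subset\D\times S$ be the zero set of $J\circ\Phi$. By Lemma \ref{lema:redundant}, the projection $\Sigma\to S$ is proper and finite. The irreducible component $\Sigma_0$ of $\Sigma$ that contains $H$ has the same dimension as $S$, so it projects onto $S$. By (N2), the only point of $\Sigma$ over $\sigma=0$ is $(0,0)$. Hence $(0,0)\in\Sigma_0$. The analytic set $\Phi^{-1}(Z)$ contains the open subset $H$ of $\Sigma_0$, and therefore it contains $\Sigma_0$. We conclude that $x_0=\Phi(0,0)\in Z$.

This proves Proposition \ref{pro:family}, and with it Theorems \ref{teo:technical} and \ref{teo:main}.

\section{Invariant Hypersurfaces and Singular Ambient Spaces}

\subsection{Invariant Hypersurfaces}
We use the following theorem of Cano and Mattei \cite{Can-M}:
\begin{quote}\em
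Every non-dicritical germ of codimension one singular holomorphic foliation on $(\C^n,0)$ has a germ of invariant analytic hypersurface through the origin.
\end{quote}

\begin{proof}[Proof of Theorem \ref{teo:hypersurface}]
Take a canonical representative of the germ. By Theorem \ref{teo:main}, it is non-dicritical at all its points. The theorem just quoted applies.
\end{proof}

In the same way, a canonical germ that is complex hyperbolic is a generalized hypersurface in the sense of \cite{Can-M-RV}. The results of that paper on nodal blocks therefore apply to it.

For log canonical foliations, Theorem \ref{teo:main} has a converse.

\begin{corollary}
A log canonical codimension one foliation on a complex manifold is canonical if and only if it is non-dicritical at every point.
\end{corollary}
\begin{proof}
One implication is Theorem \ref{teo:main}. Conversely, suppose that $a(E,\F)<0$ for some $E$. Since $\F$ is log canonical, the divisor $E$ is non-invariant. Its center is contained in $\Sing\F$, by Remark \ref{rk:center}. Lemma \ref{lema:section} then gives a map satisfying \eqref{eq:dicritical}.
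\end{proof}

\begin{example}\label{ex:pencil}
Let $F$ and $G$ be general homogeneous polynomials of degree $e$ on $\C^n$, with $n\geq3$, and take $\omega=F\,dG-G\,dF$. The exceptional divisor of the blow-up of the origin is non-invariant, and the pull-back of $\omega$ vanishes along it to order $2e$. Its discrepancy is $n-1-2e$, which is arbitrarily large for large $n$. A divisor as in Theorem \ref{teo:main} lies over $F=G=0$, where the foliation is transversally radial. Thus the first dicritical divisor that one finds need not have negative discrepancy.

The bound $-1$ cannot be improved, since the radial foliation of $\C^2$ is dicritical and log canonical.
\end{example}

\subsection{Singular Ambient Spaces}

\begin{proof}[Proof of Theorem \ref{teo:singular}]
Suppose that $E$ is a non-invariant prime divisor over $X$ whose center has dimension less than $q$. If $(X,\F)$ is of complete intersection type, Lemma \ref{lema:section} and Theorem \ref{teo:technical} show that $\F$ is not canonical.

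{\em Case a).} Local generators of the conormal sheaf show that $(X,\F)$ is of complete intersection type.

{\em Case b).} Let $N$ be a small Stein neighborhood of a point of $X$, defined by $r$ equations in an open set of $\C^{n+r}$. Let $N^\circ$ be its smooth locus. On $N^\circ$, the conormal sheaf of $\F$ is $\cO(K_X-K_\F)$. Both $K_X$ and $K_\F$ are Cartier, so this sheaf has a generator $\omega\in H^0(N^\circ,\Omega^1)$.

The space $N$ is Cohen--Macaulay, and $N\setminus N^\circ$ has codimension at least three. By Scheja's extension theorem \cite{Sch}, we have $H^0(N^\circ,\cO)=H^0(N,\cO)$ and $H^1(N^\circ,\cO)=0$. On $N^\circ$ there is an exact sequence
$$
0\to\cO^r\to\cO^{n+r}\to\Omega^1\to0.
$$
It follows that, near the given point, $\omega$ is the restriction of a holomorphic form of the ambient space. Hence $(X,\F)$ is of complete intersection type.

{\em Case c).} The center of $E$ is a point $x_0$. Write a neighborhood of $x_0$ as the quotient $\kappa:X'\to X$ of a manifold by a finite group that acts freely in codimension one. The map $\kappa$ is \'etale over the smooth locus of $X$. Let $\F'$ be the pull-back of $\F$.

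Take coordinates at a general point of $E$ as in the proof of Lemma \ref{lema:section}, and put $\varphi(t,s)=\pi(t,s,0)$. This map sends $(t=0)$ to $x_0$ and $(t\neq0)$ to the smooth locus of $X$. The pull-back of $\F$ by $\varphi$ is given by $ds=0$. After replacing $t$ by a power of $t$, the map $\varphi$ lifts to a holomorphic map $\varphi'$ with values in $X'$. The curve $\varphi'(0,s)$ is constant, so $\varphi'$ satisfies \eqref{eq:dicritical} for $\F'$.

By Remark \ref{rk:shift} and Proposition \ref{pro:family}, there is a polar family $\Phi'$ for $(X',\F')$. Since $\kappa$ is \'etale in codimension one, a generator of $\cO(mK_\F)$ pulls back to a generator of $\cO(mK_{\F'})$. Hence $\kappa\circ\Phi'$ is a polar family for $(X,\F)$. By Proposition \ref{pro:polar}, the foliation $\F$ is not canonical.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Blo} S. Bloch, {\em Semi-regularity and de Rham cohomology}, Invent. Math. 17 (1972), 51--66.

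\bibitem{Cam-S} C. Camacho, P. Sad, {\em Invariant varieties through singularities of holomorphic vector fields}, Ann. of Math. 115 (1982), 579--595.

\bibitem{Can} F. Cano, {\em Reduction of the singularities of codimension one singular foliations in dimension three}, Ann. of Math. 160 (2004), 907--1011.

\bibitem{Can-C} F. Cano, D. Cerveau, {\em Desingularization of non-dicritical holomorphic foliations and existence of separatrices}, Acta Math. 169 (1992), 1--103.

\bibitem{Can-M} F. Cano, J.-F. Mattei, {\em Hypersurfaces int\'egrales des feuilletages holomorphes}, Ann. Inst. Fourier 42 (1992), 49--72.

\bibitem{Can-M-RV} F. Cano, J.-F. Mattei, M. Ravara-Vago, {\em Invariant hypersurfaces and nodal components for codimension one singular foliations}, arXiv:1908.08324.

\bibitem{Cas-S} P. Cascini, C. Spicer, {\em MMP for co-rank one foliations on threefolds}, Invent. Math. 225 (2021), 603--690.

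\bibitem{Cas-S2} P. Cascini, C. Spicer, {\em Recent progress on the Minimal Model Program for foliations}, arXiv:2604.09027.

\bibitem{Cha-C} C.-W. Chang, Y.-A. Chen, {\em On toric and toroidal foliations}, arXiv:2308.05053.

\bibitem{CHLX} G. Chen, J. Han, J. Liu, L. Xie, {\em Minimal model program for algebraically integrable foliations and generalized pairs}, arXiv:2309.15823.

\bibitem{Ein-M-Y} L. Ein, M. Musta\c{t}\u{a}, T. Yasuda, {\em Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. 153 (2003), 519--535.

\bibitem{Jou} J.-P. Jouanolou, {\em \'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem{Kol-M} J. Koll\'ar, S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{McQ} M. McQuillan, {\em Canonical models of foliations}, Pure Appl. Math. Q. 4 (2008), 877--1012.

\bibitem{Mor} S. Mori, {\em Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979), 593--606.

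\bibitem{Mus} M. Musta\c{t}\u{a}, {\em Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001), 397--424.

\bibitem{Sch} G. Scheja, {\em Fortsetzungss\"atze der komplex-analytischen Cohomologie und ihre algebraische Charakterisierung}, Math. Ann. 157 (1964), 75--94.

\bibitem{Spi-S} C. Spicer, R. Svaldi, {\em Local and global applications of the Minimal Model Program for co-rank 1 foliations on threefolds}, J. Eur. Math. Soc. 24 (2022), 3969--4025.

\end{thebibliography}
\end{document}
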